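# The characteristic polynomial of a random matrix has full Galois group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with probability tending to one, the characteristic polynomial of the random graph $G(n,1/2)$ is irreducible over $\mathbb Q$ and has Galois group $\mathfrak S_n$. The same holds for symmetric and non-symmetric random matrices with any fixed non-constant integer entry distribution. For sign matrices, irreducibility was previously known only under the extended Riemann hypothesis. The main step is an entropy argument, based on the polynomial Freiman–Ruzsa theorem, which controls factors of all degrees modulo fixed primes.

## 1. Introduction

Fix probability measures $\mu,\mu_0$ on $\mathbb Z$, with $\mu$ not a point mass. No moment assumption is made. Let $A_n$ be an $n\times n$ matrix whose off-diagonal entries have law $\mu$ and whose diagonal entries have law $\mu_0$. In the *symmetric model*, $A_n$ is symmetric and the entries on and above the diagonal are independent. This includes the adjacency matrix of an Erdős–Rényi graph with any fixed edge probability in $(0,1)$. In the *independent model*, all entries are independent. Put $\varphi_n(t)=\det(t-A_n)$.

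**Theorem 1.** *In both models:*

*(a) $\varphi_n$ is irreducible over $\mathbb Q$ with probability $1-O((\log n)^{-1/2})$;*

*(b) the Galois group of $\varphi_n$ is $\mathfrak S_n$ with probability $1-o(1)$.*

### Previous results

Tao and Vu [TV] proved that in the symmetric model $\varphi_n$ has no repeated root with high probability, answering a question of Babai. Irreducibility is much stronger. For random sign matrices it was conjectured by Babai in the 1970s and by Vu and Wood in 2009; see [E, FJSS]. The best previous results are the following.

- Eberhard [E] treated matrices with i.i.d. entries of finite support. He proved that $\varphi_n$ is irreducible with high probability, with Galois group containing the alternating group $\mathfrak A_n$, assuming the extended Riemann hypothesis (ERH). He proved irreducibility unconditionally when the entries are uniform modulo a product of four distinct primes.
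- Ferber, Jain, Sah and Sawhney [FJSS] proved irreducibility for symmetric sign matrices, also assuming ERH.
- For sign matrices without ERH, only factors of small degree had been excluded. O'Rourke and Wood [OW] reached degree $n^{1/2-\varepsilon}$ in the independent model, and Xiang [X, Remark 14.5] reached degree $n^{1/12-\varepsilon}$ in the symmetric model.

Part (a) removes ERH, although our error term is much weaker than the conditional one in [FJSS]. Part (b) also rules out $\mathfrak A_n$, which to our knowledge was not known even under ERH.

Theorem 1 strengthens simplicity of the spectrum in two ways. With high probability, the eigenvalues satisfy $\sum c_i\lambda_i\in\mathbb Q$ with $c_i\in\mathbb Q$ only when all $c_i$ are equal, as one sees by applying transpositions. In particular, all differences $\lambda_i-\lambda_j$ with $i\ne j$ are distinct. Also, *every* nonzero rational vector is cyclic for $A_n$. For $G(n,1/2)$ and the all-ones vector, this is Godsil's controllability conjecture, proved in [OT].

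### Reduction modulo primes

Fix $u\neq v$ in the support of $\mu$, and call a prime $p$ *admissible* if $p\nmid2(u-v)$. The *type* of a monic polynomial over $\mathbb F_p$ is the multiset of pairs (degree, multiplicity) of its irreducible factors.

**Theorem 2.** *Fix $\gamma>0$ and distinct admissible primes $p_1,\dots,p_r$. Let $\mathcal E$ be a set of $r$-tuples of types. Suppose that independent uniform monic polynomials of degree $n$ over $\mathbb F_{p_1},\dots,\mathbb F_{p_r}$ have types in $\mathcal E$ with probability at most $n^{-\gamma}$. Then $(\varphi_n \bmod p_i)_{i\le r}$ has types in $\mathcal E$ with probability $O((\log n)^{-1/2})$, uniformly in $\mathcal E$.*

The use of several fixed primes to prove irreducibility is due to Bary-Soroker and Kozma [BK]. The difficulty here is that one row of a sign matrix has too little entropy to randomize $\varphi_n$ modulo $q=p_1\cdots p_r$.

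To overcome this, we view $A_n$ in a random orthonormal basis modulo $q$. Adding a row and column gains the entropy of a random column, and forgetting which basis vector is new loses the entropy of a basis vector. We show that the gain exceeds the loss unless the column already looks almost uniform. The entropy of the conjugacy class is only $O(n)$, and a large excess cannot persist.

Sections 2–5 treat the symmetric model. Section 6 gives the changes for the independent model.

### Results used

Write $H$ for Shannon entropy.

**(T1)** *Entropic polynomial Freiman–Ruzsa theorem* [GGMT, Theorem 1.3]. Let $X,X'$ be i.i.d. in a finite abelian group of exponent dividing $q$. There is a subgroup $\Gamma$ such that, for $U_\Gamma$ uniform on $\Gamma$ and independent of $X$,
$$H(X+U_\Gamma)-\tfrac12H(X)-\tfrac12\log|\Gamma|\ll q^3\big(H(X-X')-H(X)\big).$$

**(T2)** *Weil's bound* (see [R]). For a nonprincipal Dirichlet character $\chi$ of $\mathbb F_p[t]$ with modulus of degree at most $n$, the sum of $\chi$ over the monic irreducibles of degree $j$ is $O(np^{j/2})$.

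**(T3)** [EFG] For $1\le k\le n/2$, a uniform element of $\mathfrak S_n$ has an invariant set of size $k$ with probability $O(k^{-0.086})$.

**(T4)** [ŁP] For some $\gamma>0$, a uniform element of $\mathfrak S_n$ lies in a transitive subgroup not containing $\mathfrak A_n$ with probability $O(n^{-\gamma})$.

### Notation

The letter $P$ denotes a monic irreducible polynomial in $\mathbb F_p[t]$, called a prime, and $|P|=p^{\deg P}$. We write $v_P$ for its valuation and $\omega(f)$ for the number of distinct primes dividing $f$.

We nest the matrices, so that $A_{n+1}$ is obtained from $A_n$ by adding a column $x$, its transpose, and a diagonal entry $d$. Then
$$\varphi_{n+1}=(t-d)\varphi_n-x^\top \operatorname{adj}(t-A_n)\,x. \tag{1}$$

Let $\rho=1-\min(\mu(u),\mu(v))$. If $M$ is a matrix over a field of admissible characteristic and $x$ has independent coordinates of law $\mu$, then
$$\mathbb P(Mx=y)\le\rho^{\operatorname{rank}M}\quad\text{for every }y. \tag{2}$$
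This is Odlyzko's observation: condition on all coordinates except those indexing a column basis of $M$.

## 2. The entropy argument

Fix a product $q$ of distinct admissible primes and work over $\Lambda=\mathbb Z/q\mathbb Z$. Constants in this section depend only on $q$ and $\mu$.

For a random element $X$ of a finite ambient set $\Omega$, define the *deficiency*
$$D(X\mid Y)=\log|\Omega|-H(X\mid Y).$$
It is nonnegative, obeys the chain rule, and increases under further conditioning. The ambient set is $G=\Lambda^n$ for vectors, and the set of symmetric matrices for matrices.

Let $O_n=\{U:U^\top U=I\}$ over $\Lambda$. By Witt's theorem, $O_{n+1}$ is transitive on the sphere $\{z:z^\top z=1\}$, and the stabilizer of $e_{n+1}$ is $O_n$. Over $\mathbb F_p$ this sphere is nonempty and has $p^n(1+O(p^{-n/2}))$ points. Hence it has density $\gg1$ in $\Lambda^{n+1}$, and $|O_n|\gg q^{n(n-1)/2}$.

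Let $U$ be uniform in $O_n$, and let $x,\xi_1,\xi_2,\dots$ have law $\mu^{\otimes n}$, all independent of each other and of $A_n$. Define
$$S_m=(UA_nU^\top,U\xi_1,\dots,U\xi_m),$$
$$a_n(m)=D(S_m),\qquad \delta_n(m)=D(Ux\mid S_m),\qquad \varepsilon_n(m)=D(Ue_n\mid S_m).$$
Then $\delta_n(m)$ is nondecreasing in $m$, and
$$a_n(m+1)=a_n(m)+\delta_n(m). \tag{3}$$
The samples $\xi_i$ serve to reduce correlations, as in the conditioning arguments of [RT].

**Lemma 3.** *For $n\ge1$ and $m\ge0$,*
$$a_{n+1}(m)+\varepsilon_{n+1}(m)\le a_n(m)+\delta_n(m)+C(m+1).$$

*Proof.* The left side is $D(S_m,Ue_{n+1})$ in dimension $n+1$. The vector $Ue_{n+1}$ is uniform on the sphere, so its deficiency is $O(1)$.

Condition on its value $z$ and fix $U_z\in O_{n+1}$ with $U_ze_{n+1}=z$. Then $U'=U_z^{-1}U$ is uniform in $O_n$ and independent of the matrix and the samples. After applying $U_z^{-1}$, the data $S_m$ consist of

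- the matrix $U'A_nU'^\top$;
- the images under $U'$ of $m+1$ independent vectors of law $\mu^{\otimes n}$, namely the truncated samples and the new column;
- $m+1$ scalars.

Their deficiency is at most $a_n(m+1)+(m+1)\log q$. Now use (3). ∎

**Lemma 4.** *There are $c,C>0$ such that, for all $n\ge1$ and $m\ge0$,*
$$(1+c)\,\delta_n(m)\le3\varepsilon_n(m+1)-2\varepsilon_n(m)+C.$$

*Proof.* Write $S=S_m$, $\delta=\delta_n(m)$, $\varepsilon=\varepsilon_n(m)$ and $\varepsilon'=\varepsilon_n(m+1)$. Put
$$Z=Ux,\qquad R=Ue_n,\qquad X=Z-x_nR,\qquad \Delta=D(X\mid S,R).$$
The chain rule gives $D(Z\mid S,R)=\delta+\varepsilon'-\varepsilon$, which is at least $\delta$. Since $x_n=R^\top Z$, knowing $Z$ is equivalent, given $R$, to knowing $(X,x_n)$. Therefore
$$\delta\le\Delta\le\delta+\varepsilon'-\varepsilon+\log q. \tag{4}$$
Let $X'$ be a conditionally independent copy of $X$ given $(S,R)$, and set
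$$\sigma=H(X-X'\mid S,R)-H(X\mid S,R).$$

*Step 1: $\sigma\ge c_1\Delta-C$ for some constant $c_1\in(0,1]$.*

Condition on a value $s$ of $(S,R)$, and write $X_s,\sigma_s$ for the resulting quantities. Take $\Gamma$ from (T1) and let $\pi:G\to G/\Gamma$ be the quotient map. Since $H(X_s+U_\Gamma)=H(\pi X_s)+\log|\Gamma|$, we have
$$H(\pi X_s)+\tfrac12\big(\log|\Gamma|-H(X_s)\big)\le C\sigma_s.$$
Also $H(X_s)\le H(\pi X_s)+\log|\Gamma|$. So both $H(\pi X_s)$ and $\log|\Gamma|-H(X_s)$ are at most $2C\sigma_s$.

Write $G/\Gamma=\bigoplus_{p\mid q}\mathbb F_p^{k_p}$, and choose $p$ with $k=k_p$ largest. The vector $x$ is independent of $(U,S,R)$. Given $U$, the $p$-component of $\pi X_s$ is a linear function of $x_1,\dots,x_{n-1}$ of rank at least $k-1$. By (2),
$$H(\pi X_s)\ge(k-1)\log(1/\rho).$$
Thus $\log|G/\Gamma|\le k\log q\ll\sigma_s+1$, and hence $\log|G|-H(X_s)\ll\sigma_s+1$. Average over $s$.

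*Step 2: for $w\in\{u,v\}$ and $0<\eta<1$,*
$$D(X+wR\mid S)\ge(1-\eta)\delta-C_\eta. \tag{5}$$

Permutation matrices lie in $O_n$ and preserve the law of $(A_n,\xi_1,\dots,\xi_m)$. So $(S,X+wR)$ has the law of $(S,U\tilde x)$, where $\tilde x$ is $x$ with a uniformly random coordinate overwritten by $w$. The law of $\tilde x$ has density $N_w/(n\mu(w))$ with respect to that of $x$, where $N_w$ counts the coordinates equal to $w$.

Let $\mathcal G$ be the event $N_w(x)\ge(1-\eta)n\mu(w)$. Let $D_{\mathcal G}$ be the value of $D(Ux\mid S)$ when $x$ is conditioned on $\mathcal G$. Chebyshev's inequality gives $\mathbb P(\mathcal G^c)=O_\eta(1/n)$, so
$$\delta\le D(Ux\mid S,1_{\mathcal G})\le\mathbb P(\mathcal G)D_{\mathcal G}+O_\eta(1).$$
The law of $\tilde x$ is a mixture of two laws, one of which is the law of $x$ given $\mathcal G$, with weight $(1-\eta)\mathbb P(\mathcal G)$. Revealing the mixture component changes entropy by at most $\log2$. Hence
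$$D(U\tilde x\mid S)\ge(1-\eta)\mathbb P(\mathcal G)D_{\mathcal G}-\log2,$$
which proves (5).

*Step 3: an upper bound for $\sigma$.* This step adapts Tao's proof of the entropic Balog–Szemerédi–Gowers lemma [T].

Each of the pairs $(X+uR,X'+uR)$ and $(X+vR,X'+vR)$ determines $X-X'$. Together they determine $(X,X',R)$, because $u-v$ is a unit. Submodularity gives
$$H(X-X'\mid S)+H(X,X',R\mid S)\le2H(X+uR\mid S)+2H(X+vR\mid S).$$
With $g=\log|G|$, the first term is at least $\sigma+g-\Delta$, and the second equals $3g-\varepsilon-2\Delta$. By (5) and (4),
$$\sigma\le\varepsilon+3\Delta-4(1-\eta)\delta+O_\eta(1)\le3\varepsilon'-2\varepsilon-(1-4\eta)\delta+O_\eta(1).$$
Step 1 and (4) give $\sigma\ge c_1\delta-C$. Take $\eta=c_1/8$. ∎

From now on write $a_n=a_n(0)$ and $\delta_n=\delta_n(0)$.

**Proposition 5.** *We have $\delta_n\ll\big(1+\max_{k\le n}a_k\big)^{1/2}$.*

*Proof.* Let $M\ge\max(1,6/c)$. Use a bar for the average over $m\ge0$ with weights $M^m/(M+1)^{m+1}$. This distribution has mean $M$, and (3) gives
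$$\bar a_k=a_k+M\bar\delta_k.$$
The average of $\varepsilon_k(m+1)$ is at most $(1+1/M)\bar\varepsilon_k$. So Lemma 4 gives
$$\bar\delta_k\le(1-c')\bar\varepsilon_k+C, \tag{6}$$
with $c'>0$ and $C$ independent of $M$.

Put $\Phi_k=\bar a_k+\bar\varepsilon_k$. Lemma 3 gives $\Phi_{k+1}\le\bar a_k+\bar\delta_k+O(M)$. Suppose $\Phi_{k+1}>\Phi_k$. Then $\bar\varepsilon_k\le\bar\delta_k+O(M)$, so $\bar\delta_k=O(M)$ by (6), and therefore $\Phi_{k+1}\le a_k+O(M^2)$. Since $\Phi_1=O(M)$, induction yields
$$M\delta_n\le M\bar\delta_n\le\Phi_n\le\max_{k\le n}a_k+O(M^2).$$
Take $M$ to be a large constant times $(1+\max_{k\le n}a_k)^{1/2}$. ∎

## 3. Moduli of small degree

In this section $n$ is large, and constants depend only on $\mu$ unless indicated. Put
$$K=\lfloor n^{1/10}\rfloor,\qquad L=\lfloor n^{1/100}\rfloor.$$
For $n/2\le m\le n$, call $A=A_m$ *good* if the following hold modulo every admissible $p\le n^{1/20}$.

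- **(G1)** $\dim\ker(A-\alpha)\le K$ for every $\alpha\in\overline{\mathbb F}_p$ of degree at most $K$.
- **(G2)** $\operatorname{rank}(A\Theta-\Theta A)\ge m/6$ for every diagonal matrix $\Theta$ over $\mathbb F_p$ in which each diagonal value occurs fewer than $m/3$ times.

**Lemma 6.** *The matrix $A_m$ is good with probability at least $1-e^{-cK}$.*

*Suppose $A=A_m$ is good and $p\le n^{1/20}$ is admissible. Let $g,F\in\mathbb F_p[t]$ satisfy $g\ne0$ and $\deg g<\deg F\le K$, with $F(A)$ invertible. Then $M=g(A)F(A)^{-1}$ has an invertible submatrix $M[I,J]$ with $I\cap J=\emptyset$ and $|I|=|J|\ge m/60$.*

*Proof.* If $A-\alpha$ has corank at least $K$, then some $K$ columns lie in the span of the others. Writing $M_{ij}$ for the corresponding blocks of $A-\alpha$, symmetry gives $M_{22}=M_{21}Y$ for every solution $Y$ of $M_{11}Y=M_{12}$. So the $K\times K$ block $M_{22}$ is determined by the other entries. This has probability at most $m^K\rho^{K(K-1)/2}$, and there are at most $n^{K+1}$ pairs $(p,\alpha)$.

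For $\Theta$ as in (G2), some union of its level sets has size between $m/3$ and $2m/3$. Hence $A\Theta-\Theta A$ contains an $s\times s$ submatrix, with $s=\lceil m/3\rceil$, whose entries are nonzero multiples of independent $\mu$-variables. By (2), its rank is at most $s/2$ with probability at most $2^s\rho^{s^2/4}$. A union bound over $p$ and $\Theta$ proves the first claim.

Now take a largest invertible $M[I,J]$ with $I\cap J=\emptyset$, and suppose its size $s$ is less than $m/60$. By maximality,
$$M_{ij}=M[i,J]\,M[I,J]^{-1}M[I,j]$$
for distinct $i,j\notin I\cup J$. Thus $M=\Theta+E$, with $\Theta$ diagonal and $\operatorname{rank}E\le5s$. Since $M$ commutes with $A$, we get $\operatorname{rank}(A\Theta-\Theta A)\le10s<m/6$.

By (G2), some value $\theta$ occurs at least $m/3$ times in $\Theta$. So $\dim\ker(M-\theta)\ge m/4$. But this kernel is $\ker(g-\theta F)(A)$, and $g-\theta F\neq0$. By (G1) it has dimension at most $K^2$, a contradiction. ∎

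The next proof uses decoupling, as in [CTV].

**Lemma 7.** *Condition on a good $A=A_m$. Let $N\le n^{1/20}$ be a product of distinct admissible primes. For each $p\mid N$, let $F_p\in\mathbb Z[t]$ be monic, of degree at most $K$, and coprime to $\varphi_m$ modulo $p$. Put*
$$\mathcal R=\prod_{p\mid N}\mathbb Z[t]/(p^2,F_p).$$
*Let $X$ be an $m\times b$ matrix of independent $\mu$-variables, with $b\le K^2+1$. Then $X^\top(t-A)^{-1}X$ is within total variation distance $e^{-\sqrt n}$ of a uniform symmetric matrix over $\mathcal R$. In particular, $\varphi_{m+1}$ is within $e^{-\sqrt n}$ of uniform in $\mathcal R$.*

*Proof.* Modulo $(p^2,F_p)$ we have
$$(t-A)^{-1}=-F_p(A)^{-1}Q(t,A),\qquad Q(t,s)=\frac{F_p(t)-F_p(s)}{t-s}.$$
The coefficients of $Q$, as a polynomial in $s$, form a basis of $\mathbb Z[t]/(p^2,F_p)$ over $\mathbb Z/p^2$. So a nontrivial additive character, evaluated at $X^\top(t-A)^{-1}X$, has the form
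$$\exp\Big(\frac{2\pi\sqrt{-1}}{N^2}\sum_{i\le j}X_i^\top M_{ij}X_j\Big),\qquad M_{ij}\equiv g_{ijp}(A)F_p(A)^{-1}\pmod{p^2}.$$
Here the $X_i$ are the columns of $X$, $\deg g_{ijp}<\deg F_p$, and some $g_{ijp}$ is nonzero modulo $p^2$.

Fix such $i,j,p$, and write $g_{ijp}=p^eg$ with $e\in\{0,1\}$ and $g\not\equiv0\pmod p$. Take $M,I,J$ from Lemma 6. Condition on all entries except $y=X_i|_I$ and $z=X_j|_J$. The only term involving both is $y^\top M'z$, where $M'$ is $M_{ij}[I,J]$, doubled if $i=j$.

Every nontrivial Fourier coefficient of $\mu$ modulo $N^2$ has modulus at most $1-\tau$, where $\tau=cN^{-4}$. Let $z'$ be an independent copy of $z$. By Cauchy–Schwarz, the squared modulus of the expected character is at most
$$\mathbb E\prod_{k\in I}\Big(1-\tau+\tau\,1\big\{(M[I,J](z-z'))_k\equiv0\bmod p\big\}\Big)\le(1-\tau+\tau\rho)^{|I|}.$$
The inequality follows by expanding the product and using (2). The right side is at most $\exp(-cn^{4/5})$, while the number of characters is $\exp(O(\sqrt n\log n))$. Fourier inversion proves the first claim. The second follows from (1), since $\varphi_m$ is a unit of $\mathcal R$. ∎

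**Lemma 8.** *Let $p\le n^{1/20}$ be admissible and $\deg P\le L$. Then*
$$\mathbb P(P^j\mid\varphi_k)\le(j+1)|P|^{-j}+e^{-cK}\qquad(k\in\{n,n+1\},\ j\deg P\le K), \tag{7}$$
$$\mathbb P(P\mid\varphi_n,\ P^j\mid\varphi_{n+1})\le C|P|^{-1-j}+e^{-cK}\qquad(j=1,2). \tag{8}$$

*Proof.* As in [FJSS], we first wait for the corank to reach zero. Let $\alpha$ be a root of $P$, and suppose $A_m-\alpha$ has corank $g\ge1$. By (2), the next column lies outside its column space with probability at least $1-\rho^g$, and then the corank drops by one. So the corank descends directly to zero with probability at least $\prod_{g\ge1}(1-\rho^g)>0$.

Split $[n-K^2,n]$ into $K$ intervals of length $K$ and use (G1). Outside an event of probability $e^{-cK}$, there is a first $m$ in this range with $P\nmid\varphi_m$, and $A_m$ is good. Condition on $m$ and $A_m$, and put $b=n+1-m$.

By Lemma 7, the Schur complement $\Sigma$ of $t-A_m$ in $t-A_{n+1}$ is within $e^{-\sqrt n}$ of a uniform symmetric $b\times b$ matrix over $\mathbb F_p[t]/P^j$. Its leading principal minors are $\varphi_{m+i}/\varphi_m$. We may therefore assume that $\Sigma$ is uniform. Write $Q=|P|$.

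For $0\le i\le j$, at most $Q^{ib}$ vectors have annihilator $(P^i)$, and each lies in $\ker\Sigma$ with probability $Q^{-ib}$. So $\mathbb E|\ker\Sigma|\le j+1$. If $\det\Sigma=0$, the Smith normal form shows that $|\ker\Sigma|\ge Q^j$. Markov's inequality gives (7) for $k=n+1$. The same argument for the leading block of size $b-1$ gives it for $k=n$.

Suppose both minors vanish modulo $P$. Then $\Sigma\bmod P$ has a nonzero kernel vector with last coordinate zero. This is clear if the corank is at least two. In corank one it follows from $\operatorname{adj}\Sigma=cww^\top$, where $c\neq0$ and $w$ spans the kernel. There are $O(Q^{b-2})$ possible lines, each with probability $Q^{-b}$. This proves (8) for $j=1$.

A union bound over planes shows that corank at least two has probability $O(Q^{2(b-2)}Q^{-(2b-1)})=O(Q^{-3})$. Given $\Sigma\bmod P$ of corank one, the determinant vanishes modulo $P^2$ with probability $1/Q$, because
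$$\det(\Sigma+PE)\equiv\det\Sigma+P\operatorname{tr}(E\operatorname{adj}\Sigma)\pmod{P^2}.$$
This proves (8) for $j=2$. ∎

For monic $f,h\in\mathbb F_p[t]$, define
$$\kappa(f,h)=\sum_{P\mid\gcd(f,h)}\big(v_P(f)\deg P\big)^2\le(\deg f)^2.$$

**Lemma 9.** *Modulo a fixed admissible $p$, we have $\mathbb E\,\kappa(\varphi_n,\varphi_{n+1})=O_p(1)$.*

*Proof.* Large primes are handled by a finite-field version of the first reduction in [TV]. Suppose that $\deg P>L$ and that $P$ divides $\varphi_n$ and $\varphi_{n+1}$. Take the least $m$ such that $P$ divides $\varphi_m$ and $\varphi_{m+1}$. Then $P\nmid\varphi_{m-1}$, where $\varphi_0=1$. So $A_m-\alpha$ has corank one for each root $\alpha$ of $P$.

By (1), the new column is orthogonal to all the corresponding eigenvectors, which are $\deg P$ linearly independent vectors. Given $A_m$, there are at most $m$ choices of $P$. By (2), the total probability is at most $n^2\rho^L$. These primes therefore contribute $o(1)$.

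The other primes contribute at most
$$\sum_{\deg P\le L}(\deg P)^2\Big(\mathbb P\big(P\mid\gcd(\varphi_n,\varphi_{n+1})\big)+\sum_{j=2}^nj^2\,\mathbb P(P^j\mid\varphi_n)\Big).$$
Apply (7) and (8), replacing $j$ by $\lfloor K/\deg P\rfloor$ in (7) when $j\deg P>K$. The result is
$$\ll\sum_P(\deg P)^2|P|^{-2}+n^5p^{L}e^{-cK}\ll_p1.\qquad∎$$

## 4. Proof of Theorem 2

Let $p$ be odd, let $B$ be a symmetric $n\times n$ matrix over $\mathbb F_p$ with characteristic polynomial $f$, and let $d\in\mathbb F_p$. For $z\in\mathbb F_p^n$ put
$$h_z=(t-d)f-z^\top\operatorname{adj}(t-B)z.$$
Let $\mathcal S$ be the set of $P\mid f$ for which $\operatorname{adj}(t-B)\not\equiv0\pmod P$. For such $P$ the adjugate has rank one modulo $P$, so we may write $-\operatorname{adj}(t-B)\equiv c_Pww^\top$ with $c_P\ne0$. With $\chi_P$ the quadratic character modulo $P$, define
$$W(h)=\prod_{P\in\mathcal S}\big(1+\chi_P(c_Ph)\big),\qquad 0\le W(h)\le2^{\omega(f)}.$$

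**Lemma 10.** *For every monic $h$,*
$$\#\{z:h_z=h\}\le p^{\kappa(f,h)}W(h).$$
*For every $z$, at most $p^{\kappa(f,h_z)}2^{\omega(f)}$ orthogonal matrices commute with $B$.*

*Proof.* Assume $h=h_z$. Consider the primary decomposition $\mathbb F_p^n=\bigoplus_{P\mid f}V_P$ for $B$. It is orthogonal, so the bilinear form is nondegenerate on each $V_P$. By partial fractions, $h$ determines each $z_P^\top(t-B)^{-1}z_P$, and hence all the numbers $z_P^\top B^iz_P$.

Suppose $P\nmid h$, and let $e=v_P(f)$. The denominator of $z^\top(t-B)^{-1}z=t-d-h/f$ is divisible by $P^e$. So $z_P$ has annihilator $(P^e)$ and generates $V_P$. Any vector of $V_P$ giving the same numbers has the form $g(B)z_P$, where
$$z_P^\top B^i\big(g(B)^2-1\big)z_P=0\quad\text{for all }i.$$
Nondegeneracy gives $g^2\equiv1$, and so $g\equiv\pm1\pmod{P^e}$. Thus there are only two choices for $z_P$, and an isometry commuting with $B$ acts as $\pm1$ on $V_P$. Also $P\in\mathcal S$ and $c_Ph$ is a nonzero square modulo $P$, so the corresponding factor of $W(h)$ is $2$.

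If $P\mid h$, the corresponding factor of $W(h)$, if present, is $1$. Both $V_P$ and $\operatorname{End}V_P$ have at most $p^{(\dim V_P)^2}$ elements. Multiply over $P$. ∎

Now let $q=p_1\cdots p_r$ and work modulo $q$. Take $B=UA_nU^\top$ and $Z=Ux$, where $x$ is the new column. By (1), $\varphi_{n+1}=h_Z$. Since $d$ is independent of $(B,Z)$, we have $D(Z\mid B,d)=\delta_n$. Put
$$D_n=n\log q-H(\varphi_n\bmod q),\qquad \Omega_n=\sum_{p\mid q}\mathbb E\,\omega(\varphi_n\bmod p).$$

**Proposition 11.** *For $n\ge2$, we have $D_n,\Omega_n=O(\log n)$ and $\delta_n=O(\sqrt{\log n})$.*

*Proof.* Given its $O_n$-orbit, $B$ is uniform on that orbit, and the orbit determines $\varphi_n\bmod q$. Hence
$$H(B)\ge H(\varphi_n\bmod q)+\log|O_n|-\mathbb E\log|\operatorname{Stab}B|.$$
Lemmas 9 and 10 give
$$a_n\le D_n+\Omega_n\log2+C. \tag{9}$$
Next, working modulo $q$,
$$H(\varphi_{n+1})\ge H(Z\mid B,d)-H(Z\mid B,d,\varphi_{n+1}).$$
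The last entropy is at most the expected logarithm of the size of the fibre of $z\mapsto h_z$ containing $Z$. The same lemmas give
$$D_{n+1}\le\delta_n+\Omega_n\log2+C. \tag{10}$$

For a uniform monic $f$ of degree $n$ over $\mathbb F_p$, counting ordered factorizations into four monic factors shows that $\mathbb E\,4^{\omega(f)}\le\binom{n+3}3$. Jensen's inequality gives $\mathbb EF(\varphi_n)\le D_n+\log\mathbb E_{\rm unif}\,e^F$ for every real function $F$. Therefore
$$\Omega_n\log4\le D_n+r\log\tbinom{n+3}3. \tag{11}$$

Let $D^*=\max_{k\le n+1}D_k$. By (9) and (11), $\max_{k\le n}a_k\ll D^*+\log n$. Proposition 5, (10) and (11) then give
$$D^*\le\tfrac12D^*+C\sqrt{D^*+\log n}+C\log n.$$
So $D^*=O(\log n)$, and the other two bounds follow. ∎

The weight $W$ has almost no effect on types, by the following lemma.

**Lemma 12.** *Fix $p$. Let $\chi$ be a nonprincipal character with modulus of degree at most $n$. Then*
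$$\sum_\tau\Big|\sum_{h\text{ of type }\tau}\chi(h)\Big|\ll p^{n+1}e^{-c\sqrt n},$$
*where $\tau$ runs over the types of monic polynomials of degree $n+1$.*

*Proof.* Suppose $\tau$ has $k\ge1$ prime factors of multiplicity one and of some degree $j\ge\sqrt n$. Let $\tau'$ be obtained by deleting one of them. Then
$$k\sum_{h\text{ of type }\tau}\chi(h)=\sum_{h'\text{ of type }\tau'}\chi(h')\sum_{\deg P=j,\ P\nmid h'}\chi(P).$$
By (T2), the inner sum is $O(n^2p^{-j/2})$ times its number of terms. These types contribute an acceptable amount.

Put $\lambda=e^{1/\sqrt n}$. By Rankin's trick, the proportion of polynomials of the remaining types is at most
$$\lambda^{-n}\prod_{\deg P<\sqrt n}\Big(1-(\lambda/p)^{\deg P}\Big)^{-1}\prod_{\deg P\ge\sqrt n}\Big(1+\sum_{i\ge2}(\lambda/p)^{i\deg P}\Big)\le n^{O(1)}e^{-\sqrt n}.\qquad∎$$

*Proof of Theorem 2.* We prove the statement for $\varphi_{n+1}$. Given $(B,d)$, let $\mathcal B$ be the set of $z\in\Lambda^n$ such that the types of $h_z$ lie in $\mathcal E$ and
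$$\prod_{p\mid q}p^{\kappa(f\bmod p,\ h_z\bmod p)}\le n^{\gamma/2}.$$
If $\omega(f\bmod p)>\log^2n$ for some $p\mid q$, set $\mathcal B=\emptyset$ instead. By Lemma 9, Proposition 11 and Markov's inequality, the probability to be bounded is at most $\mathbb P(Z\in\mathcal B)+O(1/\log n)$.

Suppose $\mathcal B\ne\emptyset$. For each $p\mid q$, the weight $W$ equals $1$ plus a signed sum of at most $2^{\log^2n}$ nonprincipal characters. By Lemma 12, the measure $p^{-n-1}W(h)$ and the uniform measure induce measures on types at $\ell^1$-distance $O(e^{-c'\sqrt n})$. Lemma 10 and the Chinese remainder theorem give
$$q^{-n}|\mathcal B|\le q\,n^{\gamma/2}\big(n^{-\gamma}+O(e^{-c'\sqrt n})\big)\le\beta:=Cn^{-\gamma/2}.$$
Conditioning on whether $Z\in\mathcal B$ shows that
$$\delta_n=D(Z\mid B,d)\ge\mathbb P(Z\in\mathcal B)\log(1/\beta)-\log2.$$
Proposition 11 finishes the proof. ∎

## 5. Proof of Theorem 1

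We prove the theorem for $\varphi_{n+1}$. We use the estimates
$$\sum_{\deg P\le L}|P|^{-1}\le1+\log L,\qquad\sum_P|P|^{-2}\ll p^{-1},\qquad\sum_P|P|^{-3}\ll p^{-2}.$$
We also use the following comparison.

**(C)** The probability that a uniform monic polynomial is squarefree, with $m_j$ prime factors of degree $j$ for each $j$, is at most $\prod_j(j^{m_j}m_j!)^{-1}$. This product is the probability of the corresponding cycle type for a uniform permutation.

All of these follow from the fact that there are at most $p^j/j$ primes of degree $j$.

### 5.1. Factors of degree at most $L$

Let $y=n^{1/50}$ and condition on a good $A_n$. For a prime $p\in[y,2y]$, let $\mathcal Q_p$ be the set of $P\nmid\varphi_n$ with $\deg P\le L$. Let $E_p$ be the event that no $P\in\mathcal Q_p$ divides $\varphi_{n+1}$, and put
$$\theta_p=\prod_{P\in\mathcal Q_p}(1-|P|^{-1})\gg1/L.$$
For distinct $p,p'\in[y,2y]$ we claim that
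$$\mathbb P(E_p)=\theta_p+O(n^{-10}),\qquad\mathbb P(E_p\cap E_{p'})=\theta_p\theta_{p'}+O(n^{-10}).$$

To see this, apply the Bonferroni inequalities at depths $J=\lceil\log^2n\rceil$ and $J-1$. There are $\exp(O(JL\log n))$ terms. Each involves moduli of degree at most $JL\le K$, so Lemma 7 evaluates it with error $e^{-\sqrt n}$. The truncation error is at most $(2+2\log L)^J/J!$. This proves the claim.

By Chebyshev's inequality, some $E_p$ occurs with probability $1-O(L\log y/y)$. Now remove the conditioning. By (8), the probability that $\varphi_n$ and $\varphi_{n+1}$ share a prime of degree at most $L$ modulo some $p\in[y,2y]$ is
$$\ll\sum_{y\le p\le2y}\big(p^{-1}+p^Le^{-cK}\big)\ll1/\log n.$$
So, with probability $1-O(1/\log n)$, some reduction of $\varphi_{n+1}$ has no nonconstant factor of degree at most $L$. By Gauss's lemma, the same then holds over $\mathbb Q$.

### 5.2. Factors of larger degree

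Let $h$ be uniform and monic of degree $n+1$ over $\mathbb F_p$, and let $L<k\le(n+1)/2$. We claim that $h$ has a divisor of degree $k$ with probability $O(k^{-0.086})$.

Write $h=sh'$, where $h'$ is the product of the primes of multiplicity one. The Euler product shows that $\sum_sp^{-3\deg s/4}<\infty$, the sum running over all possible $s$. Hence $\deg s>k/2$ has probability $O(p^{-k/8})$.

Otherwise, a divisor of degree $k$ gives a divisor of $h'$ of degree $k-i$ for some $0\le i\le\deg s$. This divisor and its cofactor in $h'$ both have degree at least $k/2$. By (C) and (T3), the probability is
$$\ll\sum_s(1+\deg s)\,p^{-\deg s}\,k^{-0.086}\ll k^{-0.086}.$$

Fix $24$ admissible primes. For independent uniform polynomials, the probability that all $24$ have a divisor of some common degree $k\in(L,(n+1)/2]$ is $O(\sum_{k>L}k^{-2})=O(n^{-1/100})$. This event depends only on types. By Theorem 2, it has probability $O((\log n)^{-1/2})$ for the reductions of $\varphi_{n+1}$. Together with §5.1, this proves (a).

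### 5.3. The Galois group contains $\mathfrak A_{n+1}$

Fix an admissible $p$. A uniform polynomial has a repeated prime of degree greater than $L$ with probability $O(p^{-L})$. By Theorem 2,
$$\mathbb P\big(P^2\mid\varphi_{n+1}\text{ for some }P\text{ with }\deg P>L\big)=o(1). \tag{12}$$
With (7), this shows that $\varphi_{n+1}\bmod p$ is squarefree with probability at least $1-C/p-o(1)$, where $C$ is absolute. In that case, by Dedekind's theorem, the Galois group contains a permutation whose cycle lengths are the degrees of the prime factors.

By (C), (T4) and Theorem 2, the following event has probability $o(1)$: the reduction is squarefree and its cycle type occurs in a transitive group not containing $\mathfrak A_{n+1}$. By (a), the Galois group is transitive with probability $1-o(1)$. It therefore contains $\mathfrak A_{n+1}$ with probability at least $1-C/p-o(1)$. Since $p$ can be taken arbitrarily large, this probability tends to one.

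### 5.4. The discriminant is not a square

Fix a large $T$ and a finite set $\mathcal P$ of admissible primes greater than $T$ with $\sum_{p\in\mathcal P}1/p\ge T$. In this subsection, $O$-constants do not depend on $T$ or $\mathcal P$.

Call $(p,a)$ *available* if $p\in\mathcal P$, $0\le a<p$ and $p\nmid\varphi_n(a)$. Let $r_p$ be the number of roots of $\varphi_n$ in $\mathbb F_p$. By (7), $\mathbb Er_p\le2+o(1)$. So $\sum_{p\in\mathcal P}r_p/p^2\le1$ with probability $1-O(1/T)-o(1)$.

Condition on a good $A_n$ with this property, and apply Lemma 7 with $F_p=\prod(t-a)^2$, the product running over the available $a$. The probability that no available pair satisfies $(t-a)^2\mid\varphi_{n+1}\bmod p$ is
$$\prod_{p\in\mathcal P}(1-p^{-2})^{p-r_p}+o(1)\le e^{1-T}+o(1).$$

For each $p\in\mathcal P$, each of the following events has probability $O(p^{-2})+o(1)$. In the first three, (12) lets us restrict to primes of degree at most $L$.

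1. Some $P$ satisfies $P\mid\varphi_n$ and $P^2\mid\varphi_{n+1}$. Use (8).
2. Some $P$ satisfies $P^3\mid\varphi_{n+1}$. Use (7).
3. Two distinct primes $P,P'\nmid\varphi_n$ satisfy $(PP')^2\mid\varphi_{n+1}$. Use Lemma 7.
4. Some available $(p,a)$ satisfies $p^2\mid\varphi_{n+1}(a)$ and $p\mid\varphi_{n+1}'(a)$. Lemma 7 gives probability at most $p^{-3}+o(1)$ for each $a$.

So, with probability $1-O(1/T)-o(1)$, there is a pair $(p,a)$ such that
$$\varphi_{n+1}\equiv(t-a)^2g\pmod p,\qquad g\text{ squarefree in }\mathbb F_p[t],\quad g(a)\ne0,\quad p^2\nmid\varphi_{n+1}(a).$$
By Hensel's lemma, $\varphi_{n+1}=g_1g_2$ over $\mathbb Z_p$, where $g_1$ is an Eisenstein quadratic in $t-a$ and $g_2\equiv g$. Both $\operatorname{disc}g_2$ and $\operatorname{Res}(g_1,g_2)$ are units. Since $p$ is odd, $\operatorname{disc}g_1$ has valuation one.

Hence $p$ divides $\operatorname{disc}\varphi_{n+1}$ exactly once, and the Galois group is not contained in $\mathfrak A_{n+1}$. Let $n\to\infty$ and then $T\to\infty$. With §5.3, this proves (b) in the symmetric model. ∎

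## 6. The independent model

Now $A_{n+1}$ has a new column $x$ and an independent new row $y^\top$, and (1) becomes
$$\varphi_{n+1}=(t-d)\varphi_n-y^\top\operatorname{adj}(t-A_n)x.$$
Section 5 used the matrix only through Theorem 2, the first claim of Lemma 6, the last claim of Lemma 7, and Lemma 8. We list all the changes needed to prove these.

**Section 2.** Replace $O_n$ by $GL_n(\Lambda)$. It acts on all matrices by conjugation, and on $G=\Lambda^n\times\Lambda^n$ by $U(x,y)=(Ux,U^{-\top}y)$. Replace each random vector by a pair of independent vectors of law $\mu^{\otimes n}$, and replace $e_n$ by $(e_n,e_n)$. The orbit of $(e_n,e_n)$ is $\{(z,z'):z^\top z'=1\}$, which has density $\gg1$, and the stabilizer is $GL_{n-1}(\Lambda)$. So Lemma 3 holds, with $2m+1$ scalars in its proof.

In Lemma 4, let $X$ be the image under $U$ of $(x,y)$ with both last coordinates set to zero. Given $R$, knowing $Z$ is equivalent to knowing $(X,x_n,y_n)$, so (4) holds with $2\log q$. The rank in Step 1 is at least $k-2$. In Step 2 we overwrite both $x_j$ and $y_j$ by $w$. The density is then $N_w/(n\mu(w)^2)$, where $N_w$ counts the $j$ with $x_j=y_j=w$. Step 3 and Proposition 5 are unchanged.

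**Lemmas 6 and 7.** Define "good" by (G1) alone. Corank at least $K$ forces some $K$ rows into the span of the others. After conditioning on the diagonal, (2) bounds the probability of this by $m^K\rho^{K(K-1)}$.

In Lemma 7, consider $Y^\top(t-A)^{-1}X$ with $X,Y$ independent, and compare it with a uniform $b\times b$ matrix. The phases are $\sum_{i,j}Y_i^\top M_{ij}X_j$, so $I$ and $J$ need not be disjoint. By (G1), $g(A)F(A)^{-1}$ has rank at least $m-K^2$, which supplies the invertible submatrix.

**Lemmas 8 and 9.** The corank $g$ drops when the new column and row lie outside the column and row spaces. This has probability at least $(1-\rho^g)^2$. In corank one the adjugate is $ww'^\top$, with $w$ and $w'$ right and left kernel vectors. So if both minors of $\Sigma$ vanish, some right or left kernel vector has last coordinate zero, which costs a factor $2$. Corank at least two has probability $O(Q^{-4})$.

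In Lemma 9, either the new column is orthogonal to all the conjugate left eigenvectors, or the new row is orthogonal to all the conjugate right eigenvectors. This again costs a factor $2$.

**Section 4.** Suppose $h=(t-d)f-z'^\top\operatorname{adj}(t-B)z$. As in Lemma 10, $z_P$ generates $V_P$ whenever $P\nmid h$. So the centralizer of $B$ has at most $p^{n+\kappa(f,h)}$ elements, and the span of the vectors $B^iz$ has codimension at most $\kappa(f,h)$. Since $h$ determines every $z'^\top B^iz$, at most $p^{n+\kappa(f,h)}$ pairs $(z,z')$ produce $h$.

Using $|GL_n(\Lambda)|\gg q^{n^2}$ and $|G|=q^{2n}$, the inequalities (9) and (10) become
$$a_n\le D_n+C,\qquad D_{n+1}\le\delta_n+C.$$
Proposition 5 now gives $D_n,\delta_n=O(1)$. The proof of Theorem 2 applies with $W=1$ and no restriction on $\omega$.

This proves Theorems 1 and 2 in the independent model, with $O(1/\log n)$ in place of $O((\log n)^{-1/2})$. ∎
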